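\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\dive}{div}

\title{Derivation of the Vlasov-Navier-Stokes system from the motion of rigid discs in a planar fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the two-dimensional Vlasov-Navier-Stokes system from the free motion of $N$ rigid discs in an incompressible Navier-Stokes fluid. The discs start from independent random positions and velocities, and no drag law, noise or cut-off is put into the model. Convergence holds on every bounded time interval, at the rate of the initial data. The proof uses Loeper's method of estimating fields by transport distances, first to obtain the limit and then to show that the discs never touch.
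\end{abstract}

\section{Introduction}

The Vlasov-Navier-Stokes system, (VNS) for short, is a standard model for a thin spray. In the plane it reads
\begin{align}
&\dt f+v\cdot\nabla_x f+\dive_v\big((u-v)f\big)=0,\label{vns1}\\
&\dt u+u\cdot\nabla u-\Delta u+\nabla p=\int_{\R^2}(v-u)f\,dv,\qquad \dive u=0.\label{vns2}
\end{align}
The unknowns are the distribution $f(t,x,v)$ of the particles and the velocity $u(t,x)$ of the fluid. We fix initial data $(f^0,u^0)$, where $f^0$ is a bounded, compactly supported probability density on $\R^4$ and $u^0\in H^4(\R^2)$ is divergence free. There is then a unique global solution, $u$ is Lipschitz in $x$, and $f(t)=\Xi(t,\cdot)_\#f^0$, where $\Xi=(\bar X,\bar V)$ is the flow of the field $(v,u-v)$; see Lemma \ref{limit}.

The system is meant to describe the following mechanical problem. We take $N$ homogeneous rigid discs $B_j(t)=B(X_j(t),R)$, each of mass $1/N$, with
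\[
R=e^{-4\pi N}.
\]
The drag coefficient of a small disc is close to $4\pi/|\log R|$, so this is the critical size, at which the total drag is of order one. Outside the discs, the velocity $u_N$ solves the incompressible Navier-Stokes equations with unit density and viscosity and without force. It satisfies the no-slip condition $u_N=V_j+\omega_j(x-X_j)^\perp$ on $\partial B_j$, and the discs obey Newton's laws
\[
\dot X_j=V_j,\qquad \frac1N\dot V_j=\int_{\partial B_j}\Sigma n,\qquad
\frac{R^2}{2N}\dot\omega_j=\int_{\partial B_j}(x-X_j)^\perp\cdot\Sigma n .
\]
Here $\Sigma=\nabla u_N+\nabla u_N^T-p_NI$, and $n$ points into the fluid. We extend $u_N$ to the discs by their rigid velocities, and we let $\varrho$ be equal to $1$ in the fluid and to $(N\pi R^2)^{-1}$ in the discs. As usual, a \emph{weak solution} on $[0,T']$ with initial velocity $u_N^0$ is defined by three requirements:
\begin{itemize}
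\item[-] $u_N\in L^\infty(0,T';L^2)\cap L^2(0,T';H^1)$ is divergence free and equals $V_j+\omega_j(x-X_j)^\perp$ on $B_j$, the open discs are disjoint, and $X_j$ is Lipschitz with $\dot X_j=V_j$;
\item[-] for a.e. $t$,
\begin{equation}\label{energy}
\frac12\int\varrho|u_N|^2(t)+\int_0^t\!\!\int|\nabla u_N|^2\le\frac12\int\varrho(0)|u_N^0|^2;
\end{equation}
\item[-] for a.e. $t$, and every divergence-free $\varphi\in H^1((0,t)\times\R^2)$ which is at each time a rigid velocity on each disc,
\begin{equation}\label{weak}
\int\varrho\,u_N\cdot\varphi\,\Big|_0^t=\int_0^t\!\!\int\Big(\varrho\,u_N\cdot(\dt\varphi+u_N\cdot\nabla\varphi)-\nabla u_N:\nabla\varphi\Big).
\end{equation}
\end{itemize}
Let $z=(z_1,\dots,z_N)$, with $z_j=(x_j,v_j)\in\R^4$. We say that a weak solution \emph{starts from $z$} if $X_j(0)=x_j$, if $u_N^0$ is divergence free and equals $v_j+\omega_j^0(x-x_j)^\perp$ on $B_j(0)$, and if
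\begin{equation}\label{prepared}
\int_{\R^2\setminus\bigcup_jB_j(0)}|u_N^0-u^0|^2+\frac{R^2}N\sum_j|\omega_j^0|^2\le N^{-10}.
\end{equation}
We write $f_N(t)=\frac1N\sum_j\delta_{(X_j(t),V_j(t))}$ and $f_N^0=\frac1N\sum_j\delta_{z_j}$, and we denote by $W_2$ the quadratic Wasserstein distance. We can now state the result.

\begin{theo}\label{main}
For every $T>0$ there are a constant $C=C(T,f^0,u^0)$ and Borel sets $\mathcal A_N\subset\R^{4N}$, with
\[
(f^0)^{\otimes N}(\mathcal A_N)\ge1-CN^{-1/20},
\]
such that the following holds. For every $z\in\mathcal A_N$, every $T'\le T$ and every weak solution on $[0,T']$ starting from $z$, the centres of the discs stay at mutual distances larger than $N^{-3}$, and for a.e. $t\le T'$,
\begin{align}
&W_2(f_N(t),f(t))+\|u_N(t)-u(t)\|_{L^2}\le C\,W_2(f_N^0,f^0),\label{concl1}\\
&\max_j\big|(X_j,V_j)(t)-\Xi(t,z_j)\big|\le C\log N\;W_2(f_N^0,f^0).\label{concl2}
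\end{align}
\end{theo}

\textsc{Remark 1.} The expectation of $W_2(f_N^0,f^0)$ is at most $CN^{-1/4}\sqrt{\log N}$, and no measure carried by $N$ points is closer to $f(t)$ than $cN^{-1/4}$. The rate is thus optimal up to this logarithm.

\textsc{Remark 2.} Condition (\ref{prepared}) is met as soon as $u^0$ is modified by a bounded amount on the discs $B(x_j,2R)$ so as to match the velocities $v_j$. Nothing is assumed at positive times. For the construction of weak solutions with several bodies we refer to \cite{DE,SST}, which are written for a bounded container. The theorem applies to every weak solution, however it was obtained, and does not use uniqueness.

\textsc{Remark 3.} We do not settle the three-dimensional problem. There the critical radius is $R\sim1/N$, and one expects a number of contacts of order $N^2R^2\sim1$, whereas our proof works by excluding contacts.

\bigskip

Deriving (VNS) from the motion of solid particles is a long-standing open problem. The force in (\ref{vns2}) was obtained by Allaire \cite{Al} for fixed obstacles, and in \cite{DGR,Hi} for steady flows past particles whose positions and velocities are prescribed. For bodies moving freely in a Navier-Stokes fluid, the results of \cite{LT,FRZ} concern regimes in which the bodies have no effect on the limiting fluid. A formal derivation from a Boltzmann system is given in \cite{BDGR}. Flandoli, Leocata and Ricci \cite{FLR} proved a mean-field limit in two dimensions, but for Brownian point particles with a postulated, mollified drag. The closest results on actual rigid particles with inertia are for steady Stokes flow in $\R^3$: H\"ofer and Schubert \cite{HS} treat vanishing inertia, and H\"ofer, Mecherbet and Schubert \cite{HMS} treat monokinetic data for a limited time. Recent mean-field limits for singular forces, such as \cite{DJ}, concern finite-dimensional systems with pair interactions, and do not cover an interaction carried by a nonlinear fluid. To our knowledge, Theorem \ref{main} is the first derivation of (VNS) from a fluid-solid system in any dimension.

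The main idea comes from Loeper's uniqueness proof for the Vlasov-Poisson system \cite{Lo}. If two clouds of particles have bounded densities, then the $L^2$ distance between their fields is controlled by the quadratic cost of any coupling, and this closes a Gronwall estimate along the trajectories. Han-Kwan, Miot, Moussa and Moyano \cite{HMMM} used it to prove uniqueness for (VNS). We need a version for densities which are bounded only above a small scale, and we apply it twice. Comparing the discs with the solution of (VNS) gives convergence up to the first close approach. Comparing two systems of discs shows that moving one disc has very little effect on the others, and this makes a close approach improbable. We also borrow the use of correctors built on the Stokes solution, as in \cite{Al,DGR}, and the idea of Hauray and Jabin \cite{HJ} of integrating singular forces in time while keeping track of distances in phase space.

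\section{Preliminary results on Wasserstein distances and Stokes kernels}

We write $A\les B$ if $A\le CB$ with $C$ depending only on $T,f^0,u^0$. We always take $N$ large; for the remaining values one enlarges $C$ and takes $\mathcal A_N=\emptyset$. The norm of $L^p(\R^2)$ is $\|\cdot\|_p$. We fix the parameters
\[
L=\log N,\quad \gamma=N^{-1/50},\quad\delta=N^{-1/5},\quad d=N^{-3},\quad\eps=N^{-4},\quad\ell=N^{-11}.
\]

\begin{defi}
For probability measures $\mu,\nu$ on $\R^4$, $W_2(\mu,\nu)^2$ is the minimum of $\int|z-z'|^2d\pi(z,z')$ over all couplings $\pi$ of $\mu$ and $\nu$.
\end{defi}

Since $f^0$ is bounded, $N$ balls of radius $cN^{-1/4}$ carry at most half of its mass when $c$ is small. Hence, for every $z$,
\begin{equation}\label{lower}
N^{-1/4}\les W_2(f_N^0,f^0).
\end{equation}
In the other direction, Theorem 1 of Fournier and Guillin \cite{FG} gives $\mathbb E\,W_2(f_N^0,f^0)^2\les LN^{-1/2}$ for independent points with a compactly supported law on $\R^4$.

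\begin{lemma}\label{sample}
There is a Borel set $\mathcal G_N\subset(\operatorname{supp}f^0)^N$, of probability at least $1-CN^{-1/20}$, on which $|x_j-x_k|>d$ for $j\ne k$ and
\begin{gather}
W_2(f_N^0,f^0)\le N^{-2/9},\qquad\sup_{y\in\R^4}f_N^0(B(y,\delta))\les\delta^4,\label{good1}\\
\max_j\frac1N\sum_{k\ne j}|z_j-z_k|^{-2}\le N^{1/20}.\label{good2}
\end{gather}
\end{lemma}

\textsc{Proof.} The condition on the $x_j$ fails with probability $\les N^2d^2$. By Markov's inequality, the bound on $W_2$ fails with probability $\les LN^{-1/18}$. By Chernoff's inequality and a union bound, with probability at least $1-1/N$, each dyadic cube of side $r\in[1/N,1]$ contains $\les Nr^4+L$ points. This gives the second part of (\ref{good1}). Finally, $\min_{j\ne k}|z_j-z_k|\ge N^{-13/25}$ except with probability $\les N^{-2/25}$. Summing over dyadic shells, the left side of (\ref{good2}) is then $\les1+LN^{1/25}$. $\hfill\Box$

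\bigskip

Let $S(s,x)$ be the kernel of $e^{s\Delta}\mathbb P$, where $\mathbb P$ is the Leray projector. It satisfies the classical bounds $|\nabla^kS(s,x)|\le C_k(\sqrt s+|x|)^{-2-k}$; see \cite{LR}.

We choose a smooth radial function $\chi$, supported in $\{1/2\le|x|\le1\}$, with $\int\chi=1$ and $\int|x|^2\chi=(R/\ell)^2$. It changes sign. Taking it as a combination of two fixed functions, we may assume that it is bounded in every $C^k$ uniformly in $N$. Set $\chi_\ell=\ell^{-2}\chi(\cdot/\ell)$ and
\begin{gather*}
G(s,\cdot)=S(s,\cdot)*\chi_\ell,\qquad a=a(s)=\sqrt s+\ell,\\
H_s(x)=(a+|x|)^{-3},\qquad K(s)=s^{-1/2}+\delta a^{-2}.
\end{gather*}
Then $\int_0^Ta^{-2}ds\les L$, and
\begin{equation}\label{G1}
|G(s,x)|\les(a+|x|)^{-2},\qquad|\nabla G(s,x)|\les H_s(x).
\end{equation}
Indeed, this follows from the bounds on $S$ if $s\ge\ell^2$ or $|x|\ge2\ell$, and from Fourier inversion otherwise. Two points $x,y$ can be joined by a path of length $\les|x-y|$ which avoids the open disc of radius $\min(|x|,|y|)$ about the origin. Therefore
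\begin{equation}\label{G2}
|G(s,x)-G(s,y)|\les|x-y|\,\big(H_s(x)+H_s(y)\big).
\end{equation}
Convolution in time is denoted by $(K\star Y)(t)=\int_0^tK(s)Y(t-s)\,ds$.

\begin{lemma}\label{volterra}
Let $\tau\le T$, $1\le p\le\infty$, and let $Y,g\in L^p(0,\tau)$ be nonnegative. If $Y\les g+K\star Y$, then $\|Y\|_{L^p(0,\tau)}\les\|g\|_{L^p(0,\tau)}$.
\end{lemma}

\textsc{Proof.} We have $\int_0^Te^{-\lambda s}K(s)ds\les\lambda^{-1/2}+\delta L$, which is small for a large fixed $\lambda$. Multiply the inequality by $e^{-\lambda t}$ and apply Young's inequality. $\hfill\Box$

\bigskip

For our data, (VNS) has a unique global weak solution satisfying the energy inequality; see \cite{HMMM}. On $[0,T]$, $f$ is bounded, has bounded kinetic energy and is transported by the DiPerna-Lions flow, $u\in L^\infty_tL^2\cap L^2_tH^1$, and $|v-u|^2f$ is integrable. We record its further regularity.

\begin{lemma}\label{limit}
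On $[0,T]$, the support of $f$ is bounded, $u\in C_t(L^2\cap L^\infty)$, and $\nabla u$ is bounded.
\end{lemma}

\textsc{Proof.} By interpolation, $\int f\,dv\in L^\infty_tL^2$. By the Cauchy-Schwarz inequality, the right side of (\ref{vns2}) lies in $L^2_tL^{4/3}$. Also $u\cdot\nabla u\in L^{4/3}_{t,x}$. As $\|S(s)\|_4\les s^{-3/4}$, Duhamel's formula gives $u\in L^1_tL^\infty$. So $f$ has bounded support, the force lies in $L^\infty_tL^2$, and the two-dimensional theory gives $u\in C_tH^1$. Now $u\otimes u\in L^\infty_tL^4$, and Duhamel's formula shows that $u$ is bounded. The force is then bounded too. Since $\|\nabla S(s)\|_1\les s^{-1/2}$, Lemma \ref{volterra} applied to difference quotients bounds $\nabla u$. Continuity in $L^\infty$ follows by interpolation. $\hfill\Box$

\section{Proof of Theorem \ref{main}}

\subsection{$L^2$ estimates along a coupling}

Loeper's inequality \cite{Lo} states that
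\[
\|\nabla\Delta^{-1}(\rho_1-\rho_2)\|_2\le\max_i\|\rho_i\|_\infty^{1/2}\,W_2(\rho_1,\rho_2).
\]
It gives no information on empirical measures, and we first prove a substitute. We call a probability measure $\nu$ on $\R^2$ \emph{spread} if $\nu(B(x,\delta))\les\delta^2$ for all $x$. Then $\nu(B(x,r))\les r^2+\delta^2$ for all $r$, and summing over dyadic shells gives, uniformly in $x$,
\begin{align}
&\int H_s(x-y)\,d\nu(y)\les a^{-1}+\delta^2a^{-3},\label{sp1}\\
&\int(a+|x-y|)^{-2}d\nu(y)\les\log(2+1/a)+\delta^2a^{-2}\les K(s).\label{sp2}
\end{align}

\begin{lemma}\label{transport}
Let $0<s\le T$ and let $\nu$ be spread.
\begin{enumerate}
\item For $b\in L^2(\R^2)$,
\[
\|H_s*b\|_2+\|H_s*b\|_{L^2(\nu)}\les K(s)\|b\|_2,\qquad\|H_s*b\|_\infty\les a^{-2}\|b\|_2 .
\]
\item On a probability space $(\Omega,\pi)$, let $X,X'$ have spread laws, and let $|F|,|F'|\les1$ with $|F-F'|\les g+e$, where $g,e\ge0$. Set
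\[
J(x)=\int\big(G(s,x-X)F-G(s,x-X')F'\big)\,d\pi
\]
and $q=\|X-X'\|_{L^2(\pi)}+\|g\|_{L^2(\pi)}$. Then
\[
\|J\|_2\les K(s)\,q+a^{-2}\|e\|_{L^1(\pi)}.
\]
If $s\ge\delta^2$, the same bound holds for $\|J\|_{L^2(\nu)}$, and moreover $\|J\|_\infty\les a^{-2}(q+\|e\|_{L^1(\pi)})$.
\end{enumerate}
\end{lemma}

\textsc{Proof.} By Schur's test, the kernel $H_s(x-y)$ maps $L^2(\nu_1)$ to $L^2(\nu_2)$ with norm at most $\|H_s*\nu_1\|_\infty^{1/2}\|H_s*\nu_2\|_\infty^{1/2}$. Let each $\nu_i$ be either spread or the Lebesgue measure. By (\ref{sp1}) and $\|H_s\|_1\les a^{-1}$, the norm is $\les K(s)$, provided that one of the two is the Lebesgue measure or that $s\ge\delta^2$. Similarly $H_s^2*\nu_1\les a^{-4}$ if $\nu_1$ is the Lebesgue measure or if $s\ge\delta^2$. In these cases the norm from $L^2(\nu_1)$ to $L^\infty$ is $\les a^{-2}$. This proves the first part.

For the second part, note that $|G(s,x)|\les H_s(x)+(1+|x|)^{-2}$. By (\ref{G2}), the integrand of $J$ is bounded by a constant times
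\[
\big(H_s(x-X)+H_s(x-X')\big)\big(|X-X'|+g\big)+\frac{g}{(1+|x-X|)^2}+|G(s,x-X)|\,e .
\]
For the first term, condition on $X$ or on $X'$ and use the operator bounds above. The kernel of the second term belongs to $L^2\cap L^\infty$. For the third, use $\|G(s)\|_2+\|G(s)\|_\infty\les a^{-2}$. $\hfill\Box$

\bigskip

The next definition covers both the limit system and the system of discs.

\begin{defi}\label{cloud}
A \emph{cloud} on $[0,\tau]$, $\tau\le T$, consists of Lipschitz trajectories $Z=(X,\xi)$ labelled by a probability space $(\Omega,\pi)$, a number $\kappa\in[1/2,2]$ and a continuous field $w$, such that $|\xi|+\|w\|_2+\|w\|_\infty\les1$, the law of each $X(t)$ is spread,
\begin{equation}\label{ode}
|\dot X-\xi|\le\eps,\qquad\dot\xi=-F,\qquad F=\kappa\,\big(\xi-w(t,X)\big),
\end{equation}
and, up to a remainder of size $\les\ell$ in $L^\infty_t(L^2\cap L^\infty)$,
\begin{equation}\label{duhamel}
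\begin{split}
w(t)={}&e^{t\Delta}u^0+\int_0^t\!\!\int G\big(s,\cdot-X(t-s)\big)F(t-s)\,d\pi\,ds\\
&-\int_0^tS(s)*\dive(w\otimes w)(t-s)\,ds .
\end{split}
\end{equation}
We denote by $w_\sing$ the part $s\le\delta^2$ of the first integral in (\ref{duhamel}), and we set $w_\reg=w-w_\sing$.
\end{defi}

By (\ref{G1}) and (\ref{sp2}), every cloud satisfies
\begin{equation}\label{singsmall}
\|w_\sing(t)\|_\infty\les\delta^2L .
\end{equation}
Given two clouds, we mark the second with primes and write $[A]=A-A'$ for any quantity $A$.

\begin{prop}\label{stab}
Consider two clouds on $[0,\tau]$ with the same labels, and assume that $\|\nabla w_\reg\|_\infty\les1$. Let $p\in\{1,\infty\}$ and
\begin{gather*}
e=|w_\sing(t,X)-w'_\sing(t,X')|+|\kappa-\kappa'|+\eps,\\
e_p=\operatorname*{ess\,sup}_\Omega\|e\|_{L^p(0,\tau)},\qquad Q(t)=\|[Z](t)\|_{L^2(\pi)}.
\end{gather*}
Then
\begin{equation}\label{pointwise}
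|[\dot Z]|+|[F]|\les|[Z]|+|[w_\reg](t,X')|+e,
\end{equation}
and
\begin{align}
\|Q\|_{L^p_t}+\|[w]\|_{L^p_tL^2}&\les Q(0)+Le_p,\label{stab1}\\
\|[w_\reg]\|_{L^p_tL^\infty}&\les LQ(0)+L^2e_p.\label{stab2}
\end{align}
\end{prop}

\textsc{Proof.} Inequality (\ref{pointwise}) follows from (\ref{ode}) and the Lipschitz bound on $w_\reg$. Set
\[
Y=Q+\|[w]\|_2+\|[w_\reg](t,X')\|_{L^2(\pi)},\qquad\bar e=\int e\,d\pi .
\]
Integrating (\ref{pointwise}) in time gives $Q(t)\les Q(0)+e_p+\int_0^tY$.

Now subtract the two formulas (\ref{duhamel}). To the first integral we apply the second part of Lemma \ref{transport}, with $g=|[Z]|+|[w_\reg](X')|$ and with $\nu$ the law of $X'(t)$. Only its part $s\ge\delta^2$ appears in $[w_\reg]$. In the nonlinear term, the part $s\le\ell^2$ has size $\les\ell$ in $L^2\cap L^\infty$. For $s\ge\ell^2$ we have $|\nabla S(s)|\les H_s$ and $|[w\otimes w]|\les|[w]|$, so the first part of the lemma applies. We obtain
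\begin{align*}
Y&\les Q(0)+e_p+\ell+a^{-2}\star\bar e+K\star Y,\\
\|[w_\reg]\|_\infty&\les\ell+a^{-2}\star(Y+\bar e).
\end{align*}
Since $\ell\le\bar e$, $\|\bar e\|_{L^p_t}\le e_p$ and $\int_0^Ta^{-2}\les L$, Lemma \ref{volterra} gives $\|Y\|_{L^p_t}\les Q(0)+Le_p$. Both estimates follow. $\hfill\Box$

\bigskip

The solution of (VNS) is a cloud, with labels distributed according to $f^0$, $Z=\Xi$, $\kappa=1$ and $w=u$. In view of Lemma \ref{limit}, only (\ref{duhamel}) needs checking. It holds exactly with $S$ in place of $G$. The force is bounded in $L^2\cap L^\infty$, hence so is the gradient of its Duhamel integral. Convolving this integral with $\chi_\ell$ therefore changes it by $O(\ell)$.

\subsection{Lagrangian formulation with point forces}

We call a weak solution \emph{separated on $[0,\tau]$}, where $\tau\le T$, if it starts from a point of $\mathcal G_N$ and $|X_j(t)-X_k(t)|\ge d$ for all $j\ne k$ and $t\le\tau$. We fix such a solution and associate a cloud with it.

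We begin with the corrector. Let $\Gamma=|x|^2\log|x|/(8\pi)$ be the fundamental solution of $\Delta^2$. Then
\[
\Phi=\nabla^2\Gamma-(\Delta\Gamma)I=\frac1{4\pi}\Big(-\big(\log|x|+\tfrac32\big)I+\frac{x\otimes x}{|x|^2}\Big)
\]
is a fundamental solution of the steady Stokes system. Let $\sigma_r$ be the uniform probability measure on the circle $\{|x|=r\}$. Inside this circle, $\Gamma*\sigma_r$ is smooth, radial and biharmonic, hence of the form $c_1+c_2|x|^2$. Outside, we can use the mean value formula for biharmonic functions. Thus the continuous function $\Phi*\sigma_r$ equals $-\frac1{4\pi}(\log r+1)I$ for $|x|\le r$, and $\Phi+\frac{r^2}4\Delta\Phi$ for $|x|\ge r$. We set
\[
\Theta=\Phi*(\sigma_R-\chi_\ell).
\]
By the moment conditions on $\chi$, $\Theta$ vanishes for $|x|\ge\ell$. For $|x|\le R$ it equals $c_NI$, where
\[
c_N=\frac1{4\pi}\int\log\frac{|y|}R\,\chi_\ell(y)\,dy=N+O(L).
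\]
In between, $|\nabla\Theta|\les1/|x|$ and $|\Theta|\les\log(\ell/|x|)$. Consequently
\begin{equation}\label{theta1}
\|\Theta\|_\infty+\|\nabla\Theta\|_2^2\les N,\qquad\|\Theta\|_2\les\ell,\qquad
\ell^{-1}\|\Theta\|_{4/3}+\|\nabla\Theta\|_{4/3}\les\ell^{1/2}.
\end{equation}
For $b\in\R^2$ the field $\Theta b$ is divergence free, and for every divergence-free $E\in H^1$,
\begin{equation}\label{theta2}
\int\nabla(\Theta b):\nabla E=b\cdot\Big(\int E\,d\sigma_R-\int\chi_\ell E\Big).
\end{equation}

Let $\kappa=N/c_N=1+O(L/N)$. The true paths $X_j$ being given, we define $(w,\xi_j)$ by
\begin{equation}\label{aux}
\begin{split}
&\dt w+w\cdot\nabla w-\Delta w+\nabla P=\frac1N\sum_jF_j\,\chi_\ell(\cdot-X_j),\qquad\dive w=0,\\
&\dot\xi_j=-F_j,\qquad F_j=\kappa\big(\xi_j-w(t,X_j)\big),\qquad w(0)=u^0,\quad\xi_j(0)=v_j .
\end{split}
\end{equation}
For fixed $N$, the force is a bounded linear map of $(w,\xi)\in H^4\times\R^{2N}$ into $H^4$, continuous in time. The usual fixed point argument gives a unique local solution with $w\in C_tH^4\cap C^1_tH^2$. By the $H^4$ energy estimate, it continues as long as $\|w\|_\infty$ stays bounded.

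\begin{prop}\label{reduction}
Assume that the solution of (\ref{aux}) exists on $[0,\tau_*]\subset[0,\tau]$ and satisfies there
\begin{equation}\label{boot}
\|w-u\|_\infty\le\delta,\qquad\max_j|X_j(t)-\bar X(t,z_j)|\le\delta .
\end{equation}
Then, for a.e. $t\le\tau_*$,
\begin{equation}\label{close}
\|u_N-w\|_2+\max_j|V_j-\xi_j|\le\eps .
\end{equation}
Moreover $Z_j=(X_j,\xi_j)$, $\kappa$ and $w$ form a cloud on $[0,\tau_*]$, with labels uniform in $\{1,\dots,N\}$, and $\|\nabla w_\reg\|_\infty\les1$.
\end{prop}

\textsc{Proof.} \emph{Step 1: bounds on $w$.} By (\ref{boot}) and (\ref{aux}), $w$, $\xi_j$ and $F_j$ are uniformly bounded. The $L^2$ and $H^4$ energy estimates give
\[
\|w\|_{L^\infty_tL^2}+\|\nabla w\|_{L^2_tL^2}\les1,\qquad\|w\|_{H^4}+\|\dt w\|_\infty\le N^C .
\]
By (\ref{energy}), $|V_j|\les\sqrt N$.

The law $\frac1N\sum_j\delta_{X_j(t)}$ is spread. Indeed, if $X_j(t)\in B(x,\delta)$, then $\Xi(t,z_j)\in B(x,2\delta)\times B(0,C)$. The inverse flow is Lipschitz, so the preimage of this set is covered by $\les\delta^{-2}$ balls of radius $\delta$, and (\ref{good1}) applies.

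Formula (\ref{duhamel}) holds without remainder. Differentiate it in $x$. Since $\int_0^Ta^{-3}\les\ell^{-1}$, Lemma \ref{volterra} gives $\|\nabla w\|_\infty\les\ell^{-1}$. Hence
\[
|\dot F_j|\les\|\dt w\|_\infty+\sqrt N\ell^{-1}.
\]
Next differentiate (\ref{duhamel}) in $t$. Using (\ref{sp2}) for the terms containing $\dot F_j$, we find
\[
\|\dt w(t)\|_\infty\les a(t)^{-2}+\sqrt N\ell^{-1}+\big(K\star\|\dt w\|_\infty\big)(t).
\]
The first term on the right comes from the endpoint $s=t$, and its norm in $L^2_t$ is $\les\ell^{-1}$. Lemma \ref{volterra} with $p=2$ yields
\begin{equation}\label{Fdot}
\big\|\max_j|\dot F_j|\big\|_{L^2_t}\les\sqrt N\ell^{-1}.
\end{equation}

We turn to $\nabla w_\reg$. By (\ref{sp1}), the forces contribute $\les\int_{\delta^2}^Ta^{-1}ds\les1$. In the nonlinear term, write $w\otimes w=u\otimes u+M$, where $\|M\|_\infty\les\delta$ and $\|\nabla M\|_\infty\les\ell^{-1}$. As $u\otimes u$ is Lipschitz, this term contributes at most a constant times
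\[
\int_0^Ts^{-1/2}ds+\int_0^{\ell^2}\ell^{-1}s^{-1/2}ds+\int_{\ell^2}^T\frac\delta s\,ds\les1 .
\]
It only remains to prove (\ref{close}).

\emph{Step 2: a test function.} Let $\zeta$ be a smooth cut-off, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Define $\psi_j$ by $\nabla^\perp\psi_j=w-w(t,X_j)$ and $\psi_j(t,X_j)=0$. We set $\varphi=w+r$, where $r=r_1+r_2$ and
\[
r_1=\frac1N\sum_j\Theta(\cdot-X_j)F_j,\qquad r_2=-\sum_j\nabla^\perp\Big(\zeta\Big(\frac{\cdot-X_j}R\Big)\psi_j\Big).
\]
The discs $B(X_j,\ell)$ are disjoint, because $d>2\ell$. On $B_j$ we therefore have $\varphi=w(t,X_j)+F_j/\kappa=\xi_j$, and $\varphi$ is allowed in (\ref{weak}).

The functions $r_2$, $\nabla r_2$ and $\dt r_2$ are bounded by $N^C$ and supported in a set of measure $4\pi NR^2$. Their norms in $L^{4/3}$ and $L^2$ are thus at most $e^{-N}$. From (\ref{theta1}), (\ref{Fdot}) and the disjointness of the supports, we get
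\begin{gather}
\|\varphi\|_\infty+\|\nabla\varphi\|_{L^2_tL^2}\les1,\qquad\|r\|_2\les\ell,\label{phi1}\\
\|\dt r+\varphi\cdot\nabla r+r\cdot\nabla w\|_{L^2_tL^{4/3}}\les\sqrt{N\ell}.\label{phi2}
\end{gather}

\emph{Step 3: relative energy.} Let $E=u_N-\varphi$ and $\mathcal E=\frac12\int\varrho|E|^2$. Since $\varphi$ is constant on each disc and $\dive u_N=0$, the derivative of $\frac12\int\varrho|\varphi|^2$ is $\int\varrho\,\varphi\cdot(\dt\varphi+u_N\cdot\nabla\varphi)$. Together with (\ref{energy}) and (\ref{weak}), this gives for a.e. $t$
\[
\mathcal E(t)+\int_0^t\|\nabla E\|_2^2\le\mathcal E(0)-\int_0^t\mathcal R,
\]
where
\[
\mathcal R=\int\varrho\,E\cdot(\dt\varphi+u_N\cdot\nabla\varphi)+\int\nabla\varphi:\nabla E .
\]
The mean of $E$ over $B_j$, and also over $\partial B_j$, is $V_j-\xi_j$. Set
\[
\mathcal P_1=\frac1N\sum_jF_j\cdot(V_j-\xi_j),\qquad\mathcal P_2=\frac1N\sum_jF_j\cdot\int\chi_\ell(\cdot-X_j)E .
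\]
Let $\mathcal B$ be the union of the discs. Its contribution to the first integral in $\mathcal R$ is $-\mathcal P_1$. By (\ref{theta2}) and (\ref{aux}),
\[
\int\nabla r_1:\nabla E=\mathcal P_1-\mathcal P_2,\qquad
\int(\dt w+w\cdot\nabla w)\cdot E+\int\nabla w:\nabla E=\mathcal P_2 .
\]
These three contributions cancel, and we are left with
\begin{align*}
\mathcal R={}&\int_{\R^2\setminus\mathcal B}\big(\dt r+\varphi\cdot\nabla r+r\cdot\nabla w+E\cdot\nabla\varphi\big)\cdot E\\
&-\int_{\mathcal B}(\dt w+w\cdot\nabla w)\cdot E+\int\nabla r_2:\nabla E .
\end{align*}
The second line is $O(e^{-N}\|E\|_{H^1})$. In the first line we use (\ref{phi2}) and Ladyzhenskaya's inequality $\|E\|_4^2\les\|E\|_2\|\nabla E\|_2$. As $\varrho\ge1$, Young's inequality gives
\[
\mathcal E(t)\les\mathcal E(0)+N\ell+\int_0^t\big(1+\|\nabla\varphi\|_2^2\big)\mathcal E .
\]
By (\ref{prepared}), (\ref{phi1}) and Gronwall's lemma, $\mathcal E\les N^{-10}$. Since $|V_j-\xi_j|^2\le2N\mathcal E$ and $\|r\|_2\les\ell$, (\ref{close}) follows. $\hfill\Box$

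\subsection{Convergence before the first close approach}

\begin{prop}\label{meanfield}
If a weak solution is separated on $[0,\tau]$, then the solution of (\ref{aux}) exists on all of $[0,\tau]$ and satisfies (\ref{boot}). Moreover, (\ref{concl1}) and (\ref{concl2}) hold for a.e. $t\le\tau$.
\end{prop}

\textsc{Proof.} Let $\tau_*$ be as in Proposition \ref{reduction}, and put $q_0=W_2(f_N^0,f^0)$. We label both the cloud of that proposition and the solution of (VNS) by an optimal coupling of $f_N^0$ and $f^0$. We then apply Proposition \ref{stab} with $p=\infty$. Here $Q(0)=q_0$, and $e_\infty\les\delta^2L$ by (\ref{singsmall}). By (\ref{lower}), $\delta^2L^2\les q_0$. Using (\ref{singsmall}) once more, we obtain on $[0,\tau_*]$
\begin{equation}\label{mf1}
Q+\|w-u\|_2\les q_0,\qquad\|w-u\|_\infty\les Lq_0 .
\end{equation}
Each $Z_j$ thus solves the characteristic system of (\ref{vns1}) up to an error $\les Lq_0$. Since $u$ is Lipschitz,
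\begin{equation}\label{mf2}
\max_j|Z_j(t)-\Xi(t,z_j)|\les Lq_0 .
\end{equation}
By (\ref{good1}), $Lq_0=o(\delta)$. So (\ref{boot}) holds with $\delta/2$ in place of $\delta$. The quantities in (\ref{boot}) are continuous in time and vanish at $t=0$, and the solution of (\ref{aux}) continues while they are bounded. Hence we can take $\tau_*=\tau$. Finally, (\ref{concl1}) and (\ref{concl2}) follow from (\ref{mf1}), (\ref{mf2}) and (\ref{close}). $\hfill\Box$

\subsection{The influence of one disc on the others}

The precision of (\ref{concl2}) is far too low to exclude close approaches, and we need finer information on $w_\sing$. Consider a solution separated on $[0,\tau]$, with its cloud. Then $w_\sing=\frac1N\sum_kw_k$, where
\[
w_k(t,x)=\int_0^{\min(t,\delta^2)}G\big(s,x-X_k(t-s)\big)F_k(t-s)\,ds,\qquad|w_k|\les L .
\]
The velocities are bounded, so for $s\le\delta^2$ we have $|X_k(t)-X_k(t-s)|\le a(s)/2$. When we apply (\ref{G1}) and (\ref{G2}) to $w_k$, we may therefore replace $X_k(t-s)$ by $X_k(t)$ in the kernels on the right. This leads us to the quantities
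\begin{gather*}
h(x)=\int_0^{\delta^2}H_s(x)\,ds\les\min\Big(\frac1{\ell+|x|},\frac{\delta^2}{|x|^3}\Big),\\
\Lambda_j(t)=\frac1N\sum_{k\ne j}h\big(X_j(t)-X_k(t)\big).
\end{gather*}
Let $I_j$ be the set of indices $k$, including $j$, such that $|X_j(t)-X_k(t)|\le\sqrt\delta$ for some $t\le\tau$. For such a $k$, the distance is $\les\sqrt\delta$ at one of the times $m\sqrt\delta\le\tau$, with $m$ an integer. As the positions are spread,
\begin{equation}\label{neigh}
\#I_j\les\delta^{-1/2}\cdot N\delta=N\sqrt\delta .
\end{equation}

\begin{lemma}\label{encounters}
For every $j$, $\int_0^\tau\Lambda_j\,dt\le\gamma$.
\end{lemma}

\textsc{Proof.} By continuity, it is enough to prove the bound on any interval $[0,\tau_1]$ on which $\max_j\int_0^{\tau_1}\Lambda_j\le1$.

Fix $j\ne k$, and set $y=Z_j-Z_k$ and $r=|z_j-z_k|$. Apply (\ref{G2}) to the fields $w_i$ with $i\ne j,k$, and bound $w_j$ and $w_k$ by $CL$. Since $w_\reg$ is Lipschitz, we get
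\[
|\dot y|\les(1+\Lambda_j+\Lambda_k)|y|+L/N .
\]
By (\ref{good2}), $r\ge N^{-21/40}$, which is much larger than $L/N$. Gronwall's lemma, used forward and backward in time, gives $cr\le|y|\les r$ on $[0,\tau_1]$ for a constant $c>0$.

By (\ref{singsmall}), we then also have $|\dot y|\les r+\delta$. So we can cut $[0,\tau_1]$ into $\les1+\delta/r$ intervals, on each of which $y$ varies by at most $cr/8$. On such an interval there are two possibilities. Either $|X_j-X_k|\ge cr/4$ throughout, or the component of $\dot X_j-\dot X_k$ in some fixed direction is at least $cr/4$ throughout. In both cases, the integral of $(\ell+|X_j-X_k|)^{-1}$ over the interval is $\les L/r$. Hence
\[
\int_0^{\tau_1}h(X_j-X_k)\,dt\les L\Big(\frac1{|z_j-z_k|}+\frac\delta{|z_j-z_k|^2}\Big).
\]
We sum this over $k\in I_j\setminus\{j\}$, using the Cauchy-Schwarz inequality, (\ref{neigh}) and (\ref{good2}). For $k\notin I_j$ we have $h(X_j-X_k)\les\sqrt\delta$. Altogether,
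\[
\int_0^{\tau_1}\Lambda_j\les L\big(\sqrt\delta\,N^{1/20}\big)^{1/2}+L\delta N^{1/20}+\sqrt\delta\les LN^{-1/40},
\]
which is less than $\gamma$ for large $N$. $\hfill\Box$

\begin{prop}\label{influence}
Consider two solutions separated on $[0,\tau]$, starting from $z$ and $z'$. Then, for $i\ne j$,
\[
|z_i-z_i'|\les\big|[X_i-X_j](\tau)\big|+\big|[\xi_i](\tau)\big|+L\max_{k\ne i}|z_k-z_k'|+d .
\]
\end{prop}

\textsc{Proof.} We label both clouds by $\{1,\dots,N\}$, and we set
\[
b=\max_{k\ne i}|z_k-z_k'|,\qquad D=\max_k\Big(\sup_{t\le\tau}|[Z_k]|+\int_0^\tau|[F_k]|\,dt\Big).
\]
We first estimate the number $e_1$ of Proposition \ref{stab}. Fix a label $m$. The difference $w_\sing(t,X_m)-w'_\sing(t,X_m')$ splits into three parts.

The first comes from the change of positions in the terms $k\ne m$. By (\ref{G2}), it is $\les D(\Lambda_m+\Lambda_m')$. By Lemma \ref{encounters}, its time integral is $\les\gamma D$.

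The second comes from the change of positions in the term $k=m$. The argument $X_m(t)-X_m(t-s)$ of $G$ changes by at most $s(D+2\eps)$. This part is therefore
\[
\les\frac{D+\eps}N\int_0^{\delta^2}s\,a^{-3}ds\les\frac{D+\eps}N .
\]

The third comes from the change of the forces. We bound $|G|$ by $Ca^{-2}$ if $k\in I_m$, and by $C/\delta$ otherwise. By Fubini's theorem and (\ref{neigh}), the time integral of this part is $\les D(L\sqrt\delta+\delta)$.

Since $\kappa=\kappa'$, we conclude that $e_1\les\gamma D+\eps$. Also $Q(0)\le D/\sqrt N+b$. The factor $N^{-1/2}$ is the reason for estimating the field by the cost of the coupling, and not by the largest displacement. By (\ref{pointwise}), and (\ref{stab2}) with $p=1$, we have for every $k$
\begin{equation}\label{each}
|[\dot Z_k]|+|[F_k]|\les|[Z_k]|+g_k,\qquad\int_0^\tau g_k\,dt\les\theta:=L^2\gamma D+Lb+L^2\eps .
\end{equation}
Gronwall's lemma gives $D\les|z_i-z_i'|+\theta$. As $L^2\gamma\to0$ and $L^2\eps\le d$, it follows that
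\[
\theta\les L^2\gamma\,|z_i-z_i'|+Lb+d .
\]
Now use (\ref{each}) forward in time for $k=j$, and backward in time for $k=i$. This gives
\[
|[X_j](\tau)|\les\theta,\qquad|z_i-z_i'|\les|[Z_i](\tau)|+\theta .
\]
Therefore $|z_i-z_i'|\les|[X_i-X_j](\tau)|+|[\xi_i](\tau)|+\theta$, and the term $L^2\gamma|z_i-z_i'|$ in the bound for $\theta$ is absorbed by the left side. $\hfill\Box$

\subsection{Final estimate}

Let $\mathcal C_N$ be the set of $z\in\mathcal G_N$ from which some weak solution starts and brings two centres to distance $d$ at a time not exceeding $T$. We show that $\mathcal C_N$ is contained in a Borel set of probability $\les1/N$.

Take such a solution. Let $t$ be the first time at which two centres are at distance $d$, and let $i,j$ be their labels. Let $m$ be the integer with $md\le t<(m+1)d$. The solution is separated on $[0,t]$, so its velocities are bounded there by Propositions \ref{reduction} and \ref{meanfield}. Hence, for a fixed constant $C_1$,
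\begin{equation}\label{event}
|X_i(md)-X_j(md)|\le C_1d,\qquad\xi_i(md)\in\mathcal Q,
\end{equation}
where $\mathcal Q$ belongs to a fixed family of $\les d^{-2}$ squares of side $d$.

For given $(i,j,m,\mathcal Q)$, let $\mathcal F$ be the set of starting points of all solutions that are separated on $[0,md]$ and satisfy (\ref{event}). By Proposition \ref{influence}, any two points $z,z'$ of $\mathcal F$ satisfy
\[
|z_i-z_i'|\les d+L\max_{k\ne i}|z_k-z_k'| .
\]
This inequality passes to the closure $\overline{\mathcal F}$. So, once the variables $z_k$ with $k\ne i$ are fixed, the section of $\overline{\mathcal F}$ has diameter $\les d$ in $\R^4$. Since $f^0$ is bounded, Fubini's theorem gives $(f^0)^{\otimes N}(\overline{\mathcal F})\les d^4$.

There are $\les N^2d^{-1}d^{-2}$ choices of $(i,j,m,\mathcal Q)$. The union of the sets $\overline{\mathcal F}$ contains $\mathcal C_N$, and its probability is $\les N^2d=1/N$. We define $\mathcal A_N$ by removing this union from $\mathcal G_N$. By Lemma \ref{sample}, $\mathcal A_N$ has probability at least $1-CN^{-1/20}$.

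If a weak solution on $[0,T']$ starts from a point of $\mathcal A_N$, its centres stay at mutual distances larger than $d$. It is then separated on $[0,T']$, and Proposition \ref{meanfield} gives (\ref{concl1}) and (\ref{concl2}). Theorem \ref{main} is proved. $\hfill\Box$

\end{document}
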